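\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Large hyperbolic circles beyond Selberg's exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the points of an orbit of a cocompact Fuchsian group inside a hyperbolic circle of radius $R$. For every such group, and for all centres outside a set of Hausdorff dimension at most one, we improve Selberg's error term $O(e^{2R/3})$ by a power, uniformly over all orbits. For almost every centre the error is $O(e^{(5/8+\eps)R})$, again uniformly over all orbits. It follows that large circles about almost every point of a compact hyperbolic surface equidistribute in all discs of radius $e^{-(3/8-\eps)R}$. The proofs combine incidence estimates of Szemer\'edi--Trotter type for the lattice with local smoothing and with Wolff's maximal inequality for families of curves.
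\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Expanding circles and the circle problem}

Circles of growing radius equidistribute on a compact hyperbolic surface, as shown by Margulis \cite{Margulis} and Randol \cite{Randol}. Corso and Ravotti \cite{CR} obtained a precise asymptotic expansion for the averages of a regular test function along them. From it they deduced an asymptotic formula for the number of points of a lattice orbit in a disc of radius $R$.

The error term in this counting problem depends on how well circles equidistribute at scales that shrink exponentially with $R$. The best general bound is Selberg's $O(e^{2R/3})$; see \cite{Selberg} and \cite[Ch.~12]{Iwaniec}. The conjectured exponent is $1/2+\eps$ \cite{PR}. Progress beyond $2/3$ has been of three kinds.

\subsubsection*{Special points}
For the modular group and two Heegner points of different discriminants, Chatzakos, Cherubini, Lester and Risager \cite{CCLR} saved a factor $R^{1/6}$.

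\subsubsection*{Averages along the diagonal}
Suppose that the centre of the circle belongs to the orbit, and average over the centre with a smooth weight. Petridis and Risager \cite{PeRi} obtained the exponent $7/12$ for the modular group, and Bir\'o \cite{Biro1} obtained $5/8$ for every lattice. These averages are taken without absolute values. For the square mean, Bir\'o \cite{Biro2} obtained $9/14$ for the modular group.

\subsubsection*{Typical centres for a fixed orbit}
Chatzakos and Dimakis \cite{CD} proved the conjectured bound for a fixed orbit and almost every centre. Their argument rests on the orthogonality of eigenfunctions in the centre variable. They point out that their set of centres depends on the orbit, and that the method gives neither a set valid for all orbits nor any information on the diagonal.

\medskip
In this article the orbit may depend arbitrarily on both the centre and the radius. For the resulting maximal error, orthogonality and the local Weyl law give no more than Selberg's bound. We prove a power saving for all centres outside a set of dimension at most one, with no assumption of arithmeticity.

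\subsection{The setup}

Let $\Ga<\PSL_2(\R)$ be a cocompact lattice and $S=\Ga\backslash\Hyp$. Let $(f_j)$ be a real orthonormal basis of Laplace eigenfunctions on $S$, with eigenvalues $s_j(1-s_j)$. For $z,w\in\Hyp$ set
\[
\cN(R;z,w)=\#\{\gamma\in\Ga: d_\Hyp(z,\gamma w)\le R\},\qquad
\cM(R;z,w)=\sqrt\pi\sum_{1/2<s_j\le1}\frac{\Gamma(s_j-\frac12)}{\Gamma(s_j+1)}f_j(z)f_j(w)e^{s_jR},
\]
and let $E=\cN-\cM$. We study the maximal error and its exponent,
\[
E^*(X,z)=\sup_{w\in\Hyp}\ \sup_{X\le e^R\le eX}|E(R;z,w)|,\qquad
\theta(z)=\limsup_{X\to\infty}\frac{\log E^*(X,z)}{\log X}.
\]
Both are $\Ga$-invariant Borel functions of $z$. Selberg's theorem states that
\begin{equation}\label{eq:selberg}
E^*(X,z)\ll X^{2/3},
\end{equation}
so $\theta\le2/3$ everywhere. We fix a closed disc $\cK\subset\Hyp$ containing a fundamental domain for $\Ga$.

\subsection{Error terms uniform in the orbit}

\begin{thm}\label{thm:dim}
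There is an absolute constant $c>0$ with the following property. Let $1<s\le2$, and let $\nu$ be a probability measure on $\cK$ such that $\nu(B)\ll r^s$ for all discs $B$ of radius $r$. Then
\[
\int E^*(X,z)\,d\nu(z)\ll_{\Ga,\nu,s}X^{2/3-c(s-1)}.
\]
Consequently, for every $\eta>0$ the set $\{z:\theta(z)>2/3-\eta\}$ has Hausdorff dimension at most $1+\eta/c$, and the set
\[
\mathcal E=\{z\in\Hyp:\theta(z)=2/3\}
\]
has Hausdorff dimension at most one.
\end{thm}

The function $E$ is symmetric in $z$ and $w$. Selberg's exponent can therefore be lowered for the pair $(z,w)$ unless both points lie in $\mathcal E$. For typical centres the saving is much larger.

\begin{thm}\label{thm:ae}
For every $\eps>0$,
\[
\norm{E^*(X,\cdot)}_{L^3(S)}\ll_{\Ga,\eps}X^{5/8+\eps}.
\]
Consequently $\theta(z)\le5/8$ for almost every $z$.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item We do not prove that $\mathcal E$ is empty, and our results give no improvement at a prescribed pair of points. The threshold $s=1$ comes from \eqref{eq:max1} below, which yields no decay for $s\le1$.
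\item The exponent $5/8$ is the one known for general lattices for the signed average of $E(R;z,z)$ \cite{Biro1}. In Theorem~\ref{thm:ae} the absolute value and the suprema over the orbit and the radius are all taken inside the average.
\item The proof gives $c=1/20000$. We have not tried to optimize this value.
\end{enumerate}
\end{rmk}

\subsection{Equidistribution at small scales}

Suppose that $\Ga$ is torsion-free and that $S$ has injectivity radius $\varrho_S$. Let $m_{z,R}$ be the projection to $S$ of the normalized length measure on the circle of centre $z$ and radius $R$.

\begin{cor}\label{cor:circles}
Let $\theta(z)<\vartheta<1$. Then, as $R\to\infty$,
\[
m_{z,R}(B)=(1+o(1))\frac{\area(B)}{\area(S)}
\]
uniformly over all discs $B\subset S$ whose radius lies between $e^{-(1-\vartheta)R}$ and $\varrho_S$.
\end{cor}

Selberg's theorem allows radii down to $e^{-(1/3-\eps)R}$. Theorem~\ref{thm:dim} allows $e^{-(1/3+\eta)R}$, with $\eta=\eta(z)>0$, for every $z\notin\mathcal E$. Theorem~\ref{thm:ae} allows $e^{-(3/8-\eps)R}$ for almost every $z$.

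\subsection{Outline of the proofs and layout of the article}

In Cartan coordinates $(\alpha,\beta,t)$ the lattice is a point set in a three-dimensional space. The condition $d_\Hyp(z,\gamma w)=R$ defines a surface in this space. Each slice $\beta=\text{const}$ of the surface is a curve whose shape is determined by $z$, while $w$ and $R$ only translate it in the $t$-direction. After a change of variable these curves are sinusoids. The maximal error is thus controlled by an analogue of the circular maximal operator, applied to the fluctuations of the number of lattice points in small boxes.

This operator has no smoothing on $L^2$, but it does on $L^p$ for $p>2$. We therefore need moments of order larger than two for the box counts. All elements in a box share a left and a right factor. Removing these factors turns the box count into an incidence count between points and surfaces. A Szemer\'edi--Trotter bound for this count suffices for Theorem~\ref{thm:ae}. It is exactly borderline for Theorem~\ref{thm:dim}, which requires a further gain coming from the curvature of the surfaces.

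Several ideas are borrowed. The high--low argument in Sections~\ref{sec:second} and~\ref{sec:third} follows Guth, Solomon and Wang \cite{GSW} and goes back to Roth \cite{Roth}. The pigeonholing in Proposition~\ref{prop:ST} is Wolff's two-ends reduction. The separate treatment of heavy boxes resembles that of heavy tubes by Guth, Iosevich, Ou and Wang \cite{GIOW}. Sobolev embedding and the Borel--Cantelli lemma were applied to the circle problem in \cite{CD}.

Section~\ref{sec:prelim} contains the preliminaries. Sections~\ref{sec:second} and~\ref{sec:third} estimate the second and third moments of the incidence count. The main results are proved in Section~\ref{sec:count}.

\section{Preliminaries on Cartan coordinates and averages over curves}\label{sec:prelim}

\subsection{Conventions}

We fix a small $\eps>0$ and let $X$ be large. Implied constants may depend on $\Ga$, on $\eps$ and on fixed auxiliary data. We write $A\lesssim B$ if $A\ll X^{C\eps}B$ for an absolute constant $C$. A quantity is \emph{negligible} if it is $O(X^{-10})$. The parameters $N$, $L$, $T$ and $1/\delta$ lie between $1$ and $X$.

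Several definitions involve a large constant $C_0$. Each statement is proved for every value of $C_0$, and we enlarge $C_0$ on the right-hand side of an inequality without comment. This happens a bounded number of times.

\subsection{Cartan coordinates}

Elements of $\PSL_2(\R)$ are written as matrices up to sign, and $\norm{\cdot}$ is the operator norm. For $\alpha\in\T=\R/\pi\Z$, let $r_\alpha$ be the rotation by $\alpha$ and $e_\alpha=(\cos\alpha,\sin\alpha)^\top$. Put $d_L=\mathrm{diag}(L^{1/2},L^{-1/2})$. Every $g$ can be written as
\begin{equation}\label{eq:cartan}
g=\pm r_{\alpha_g}d_{\norm g^2}r_{\beta_g}^{-1}=\pm\norm g\,e_{\alpha_g}e_{\beta_g}^\top+O(\norm g^{-1}).
\end{equation}
Let $\Ga_N=\{a\in\Ga:N/C_0\le\norm a^2\le C_0N\}$. Since $\norm a^2=e^{d_\Hyp(i,ai)}$, we have $\#\Ga_N\ll N$.

Let $\mathcal I_L$ be a partition of $\T$ into $\lceil L\rceil$ equal arcs. For $I\in\mathcal I_L$, let $I^*$ be its $C_0/L$-neighbourhood.

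\begin{lem}\label{lem:factor}
For $I\in\mathcal I_L$ and $J\in\mathcal I_{L'}$ there are $g_I\in\Ga_L$ and $h_J\in\Ga_{L'}$ with the following properties.
\begin{enumerate}
\item The matrices $d_L^{-1}r_\alpha^{-1}g_I$ and $h_Jr_\beta d_{L'}^{-1}$ are bounded for $\alpha\in I^*$ and $\beta\in J^*$.
\item Let $LL'\le N$. If $a\in\Ga_N$ and $(\alpha_a,\beta_a)\in I^*\times J^*$, then $a=g_Ia'h_J$ with $a'\in\Ga_{N/LL'}$. In particular, there are $O(N/LL')$ such elements $a$.
\item An arc of length $1/N$ contains $\alpha_a$ for $O(1)$ elements $a\in\Ga_N$, and likewise $\beta_a$. An arc of length $1/L$ contains $\beta_{g_I}$ for $O(1)$ arcs $I$, and an arc of length $1/L'$ contains $\alpha_{h_J}$ for $O(1)$ arcs $J$.
\end{enumerate}
\end{lem}
\begin{proof}
By cocompactness, (1) can be arranged for one pair $(\alpha,\beta)$. It then holds for all pairs, because $d_L^{-1}r_xd_L$ is bounded for $x=O(1/L)$. Part (2) follows from (1) and \eqref{eq:cartan}. The first claim in (3) is the case $\{L,L'\}=\{N,1\}$ of (2). By (1), $\alpha_{g_I}$ lies within $O(1/L)$ of $I$, so the map $I\mapsto g_I$ is boundedly many to one. The same is true of $J\mapsto h_J$, and the remaining claims follow.
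\end{proof}

Write $z=g_zi$ and $w=g_wi$, and set
\[
b_z(\alpha)=\log|g_z^{-1}e_\alpha|^2,\qquad b^*_w(\beta)=\log|g_w^\top e_\beta|^2 .
\]
The squared Hilbert--Schmidt norm of $g_z^{-1}\gamma g_w$ is $2\cosh d_\Hyp(z,\gamma w)$. Hence, for $z,w\in\cK$ and $\gamma\in\Ga_X$,
\begin{equation}\label{eq:dist}
d_\Hyp(z,\gamma w)=\log\norm\gamma^2+b_z(\alpha_\gamma)+b_w^*(\beta_\gamma)+O(1/X).
\end{equation}

\subsection{Averages over sinusoids}

Put $\xi(\alpha)=(1,\cos2\alpha,\sin2\alpha)$. We use two known results about the curves $v=Z\cdot\xi(\alpha)$ in $\T\times\R$, indexed by $Z\in\R^3$. Since $\xi,\xi',\xi''$ are everywhere linearly independent, this family satisfies Sogge's cinematic curvature condition \cite{Sogge}.

\begin{thm}[local smoothing, \cite{GWZ,GLMX}]\label{thm:LS}
Let $\chi\in C_c^\infty(\R^3\times\T)$ and $2\le p\le4$. Then
\[
\norm{\int_\T g(\alpha,Z\cdot\xi(\alpha))\chi(Z,\alpha)\,d\alpha}_{L^p(dZ)}\ll\norm g_{W^{-1/2+\eps,p}} .
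\]
\end{thm}

For $p=4$ this is the sharp local smoothing estimate in $2+1$ dimensions. It was proved by Guth, Wang and Zhang for the wave equation, and by Gao, Liu, Miao and Xi for Fourier integral operators with cinematic curvature. The case $p=2$ is classical, and the others follow by interpolation.

Let $\Sigma_Z^\delta=\{(\alpha,v):|v-Z\cdot\xi(\alpha)|\le\delta\}$. The next result is a case of the extension, by Pramanik, Yang and Zahl, of Wolff's theorem for circles \cite{Wolff}.

\begin{thm}[\cite{PYZ}]\label{thm:W}
Let $\mathcal Z$ be a subset of a fixed ball in $\R^3$ with at most $\delta^{-\eps}r/\delta$ points in each ball of radius $r\ge\delta$. Then $\norm{\sum_{Z\in\mathcal Z}1_{\Sigma_Z^\delta}}_{3/2}\ll\delta^{-C\eps}$, with $C$ independent of $\eps$.
\end{thm}

We call $\psi$ a \emph{wavelet} if $\hat\psi$ lies in a fixed bounded subset of $C_c^\infty(\R\setminus\{0\})$. For a wavelet $\psi$ and a function $f$ supported in $\T\times[-C_0,C_0]$, define
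\[
\cA_Tf(z)=\sup_{|\rho|\le C_0}\Bigl|T\iint f(\alpha,u)\,\psi\bigl(T(u+b_z(\alpha)-\rho)\bigr)\,d\alpha\,du\Bigr|.
\]

\begin{prop}\label{prop:max}
Let $T\ge X^{1/4}$ and $1\le s\le2$. Let $\nu$ be a probability measure on $\cK$ such that $\nu(B)\ll r^s$ for all discs $B$ of radius $r$. Then
\begin{align}
\norm{\cA_Tf}_{L^p(\nu)}&\lesssim T^{\frac{3-s}p-\frac12}\norm f_p\qquad(2\le p\le4),\label{eq:max1}\\
\norm{\cA_Tf}_{L^1(\nu)}&\lesssim\norm f_3.\label{eq:max2}
\end{align}
\end{prop}
\begin{proof}
We have $e^{b_z(\alpha)}=Z(z)\cdot\xi(\alpha)$, where $z\mapsto Z(z)$ identifies $\Hyp$ with the hyperboloid model. In the coordinates $v=e^{-u}$ and $Z=e^{-\rho}Z(z)$, the curve $u=\rho-b_z(\alpha)$ becomes $v=Z\cdot\xi(\alpha)$. Both changes of coordinates are diffeomorphisms onto open sets.

The integral in the definition of $\cA_T$ equals $F(z,\rho)=\int g(\alpha,\rho-b_z(\alpha))\,d\alpha$, where
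\[
g(\alpha,u')=T\int f(\alpha,u)\psi(T(u-u'))\,du .
\]
Since $\psi$ is the derivative of a Schwartz function, $\norm g_p\ll\norm f_p$ and $\norm g_{W^{-1,p}}\ll T^{-1}\norm f_p$. Theorem~\ref{thm:LS} gives $\norm F_p\lesssim T^{-1/2}\norm f_p$ on compact sets. The same bound holds for $T^{-|j|}\partial^jF$, which is a sum of expressions of the same form with smooth amplitudes. By Sobolev embedding on cubes $Q$ of side $1/T$,
\[
\int(\cA_Tf)^p\,d\nu\ll T^{-s}\sum_Q\sup_Q|F|^p\ll T^{3-s}\sum_{|j|\le2}\norm{T^{-|j|}\partial^jF}_p^p .
\]
This proves \eqref{eq:max1}.

For \eqref{eq:max2}, choose a measurable maximizer $\rho(z)$ and let $\lambda$ be the image of $\nu$ under $z\mapsto e^{-\rho(z)}Z(z)$. It gives mass $O(r)$ to balls of radius $r$. Put $\delta=CX^\eps/T$. By H\"older's inequality it suffices to prove that
\[
\norm{\delta^{-1}\int1_{\Sigma_Z^\delta}\,d\lambda(Z)}_{3/2}\lesssim1 .
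\]
Draw $\lceil1/\delta\rceil$ independent points with law $\lambda$. By Chernoff's bound, with probability $1-O(\delta^{10})$ every ball of radius $r\ge\delta$ contains $O((r/\delta)\log X)$ of them. Apply Theorem~\ref{thm:W} on this event and the trivial bound on its complement, and take expectations.
\end{proof}

\section{An incidence problem and its second moment}\label{sec:second}

\subsection{The incidence count}

For $a\in\Ga_N$ and $p=(x,y)\in\T^2$, set
\[
\phi_a(p)=\log\bigl(|e_x^\top a\,e_y|^2/N\bigr),\qquad u_a=\log(\norm a^2/N).
\]
Let $\Omega=\T^2\times[-C_0,C_0]$, with Lebesgue measure $|\cdot|$. We say that $a$ is \emph{$\delta$-incident} to $P=(p,u)\in\Omega$ if $|u-\phi_a(p)|\le\delta$. Let $n_{N,\delta}(P)$ be the number of such $a\in\Ga_N$. Clearly $\int n_{N,\delta}\ll N\delta$.

The estimates below are trivial for bounded $N$, so we assume that $N$ is large. On a region where $\phi_a$ is bounded, \eqref{eq:cartan} gives
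\begin{equation}\label{eq:phi}
\phi_a(x,y)=u_a+\log\cos^2(x-\alpha_a)+\log\cos^2(y-\beta_a)+O(1/N),
\end{equation}
and the error bound holds for every derivative as well. Hence, where $\phi_a$ and $\phi_b$ are both bounded,
\begin{equation}\label{eq:slope}
|\partial_x(\phi_a-\phi_b)|\asymp|\alpha_a-\alpha_b|\qquad\text{if }|\alpha_a-\alpha_b|\ge C/N .
\end{equation}
For fixed $y$ this region consists of $O(1)$ intervals. Under the same condition we therefore have, for every $y$,
\begin{equation}\label{eq:pair}
|\{(x,u):a\text{ and }b\text{ are $\delta$-incident to }(x,y,u)\}|\ll\delta^2/|\alpha_a-\alpha_b| .
\end{equation}
Summing over pairs with Lemma~\ref{lem:factor}(3), we obtain
\begin{equation}\label{eq:second}
\iint n_{N,\delta}(x,y,u)^2\,dx\,du\ll N\delta+(N\delta)^2\log X\qquad\text{for every }y.
\end{equation}
These statements also hold with $(x,\alpha)$ and $(y,\beta)$ interchanged.

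\subsection{Rescaling}

Let $LL'\le N$, $I\in\mathcal I_L$ and $J\in\mathcal I_{L'}$. Write $n^{I,J}_{N,\delta}$ for the incidence count restricted to elements with $(\alpha_a,\beta_a)\in I^*\times J^*$. Define $\Theta_{I,J}(x,y,u)=(x',y',u')$ by
\[
g_I^\top e_x=\pm\lambda e_{x'},\qquad h_Je_y=\pm\lambda'e_{y'},\qquad u'=u-\log(\lambda^2\lambda'^2/LL').
\]
For $a=g_Ia'h_J$ we have the exact identity $u-\phi_a(x,y)=u'-\phi_{a'}(x',y')$. Therefore
\begin{equation}\label{eq:dom}
n^{I,J}_{N,\delta}\le n_{N/LL',\delta}\circ\Theta_{I,J}.
\end{equation}

\begin{lem}\label{lem:rescale}
Let $\Omega_{I,J}=\{n^{I,J}_{N,\delta}>0\}$. On this set $dx'/dx\asymp1/L$ and $dy'/dy\asymp1/L'$. For every measurable $F\ge0$,
\[
\sum_{I,J}\int_{\Omega_{I,J}}F\circ\Theta_{I,J}\ll LL'\int_\Omega F .
\]
\end{lem}
\begin{proof}
On $\Omega_{I,J}$ we must have $\lambda^2\asymp L$ and $\lambda'^2\asymp L'$. The first claim follows because $dx'/dx=\lambda^{-2}$ and $dy'/dy=\lambda'^{-2}$. By \eqref{eq:cartan}, $x'=\beta_{g_I}+O(1/L)$ and $y'=\alpha_{h_J}+O(1/L')$. Lemma~\ref{lem:factor}(3) shows that the images of the injective maps $\Theta_{I,J}$ have bounded overlap.
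\end{proof}

The incidence count controls the number of lattice points in small Cartan boxes.

\begin{cor}\label{cor:box}
Let $L$ be large, $L^2\le N$ and $\delta\ge1/L$. Set
\[
m(\alpha,\beta,u)=\#\{a\in\Ga_N:|\alpha_a-\alpha|\le C_0/L,\ |\beta_a-\beta|\le C_0/L,\ |u_a-u|\le\delta\}.
\]
Then $\int F(m)\ll\int F(n_{N/L^2,C\delta})$ for every nondecreasing $F$ with $F(0)=0$.
\end{cor}
\begin{proof}
Let $(\alpha,\beta)\in I\times J$ with $I,J\in\mathcal I_L$. By \eqref{eq:phi} there is a bounded function $c_{I,J}$ such that
\[
m(\alpha,\beta,u)\le n^{I,J}_{N,C\delta}(p,u+c_{I,J}(p))
\]
for every $p$ within distance $1$ of $I\times J$. Averaging over $p$ gives $\int F(m)\ll L^{-2}\sum_{I,J}\int F(n^{I,J}_{N,C\delta})$. Now apply \eqref{eq:dom} and Lemma~\ref{lem:rescale}.
\end{proof}

In particular,
\begin{equation}\label{eq:close}
\#\{(a,b)\in\Ga_N^2:|\alpha_a-\alpha_b|,\,|\beta_a-\beta_b|,\,|u_a-u_b|\le\delta\}\ll N+N^2\delta^3\log X .
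\end{equation}
For $\delta\le N^{-1/2}$ this follows from Lemma~\ref{lem:factor}(2), and for $\delta\gg1$ it is trivial. Otherwise take $L=1/\delta$. The left-hand side is then $O(\delta^{-3}\int m^2)$, and Corollary~\ref{cor:box} and \eqref{eq:second} apply.

\subsection{High and low frequencies}

\begin{lem}\label{lem:var}
Let $\psi$ be a wavelet. For $a\in\Ga_N$, let $c_a\in C^\infty(\T^2)$ be supported in $\{|\phi_a|\le C_0\}$, with derivatives of every order bounded uniformly in $a$. Then
\[
\int_{\T^2\times\R}\Bigl|\sum_{a\in\Ga_N}c_a(p)\,\psi\Bigl(\frac{u-\phi_a(p)}\delta\Bigr)\Bigr|^2dp\,du\lesssim N\delta(1+N\delta^3).
\]
\end{lem}
\begin{proof}
Expand the square and integrate in $u$. The pair $(a,b)$ contributes
\[
\delta\int c_a\overline{c_b}\,\Psi\bigl((\phi_a-\phi_b)/\delta\bigr)\,dp ,
\]
where $\Psi$ is a wavelet. Put $d=|\alpha_a-\alpha_b|+|\beta_a-\beta_b|$ and $\delta'=X^\eps\max(\delta,1/N)$.

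If $d\ge\delta'$, then by \eqref{eq:phi} the gradient of $\phi_a-\phi_b$ has size $\asymp d$ and its higher derivatives are $O(d)$. Expressing $\Psi$ through its Fourier transform and integrating by parts shows that the contribution is negligible.

If $d<\delta'$, then $\phi_a-\phi_b=u_a-u_b+O(\delta')$. The contribution is $O(\delta)$, and it is negligible unless $|u_a-u_b|\ll\delta'$. We conclude by \eqref{eq:close}.
\end{proof}

\begin{lem}\label{lem:sup}
If $N^{-1/3}\le\delta\le1$, then $n_{N,\delta}\ll N\delta\log X$ everywhere.
\end{lem}
\begin{proof}
We may assume that $\delta$ is small. Put $M=(N\delta)^{1/2}\ge1/\delta$. By Lemma~\ref{lem:factor}, each $a\in\Ga_N$ is a product $bgc$ with $b,c\in\Ga_M$ and $g\in\Ga_{1/\delta}$. If $a$ is $\delta$-incident to $(x,y,u)$, then \eqref{eq:cartan} applied to $g$ gives
\[
\phi_b(x,\alpha_g)+\phi_c(\beta_g,y)=u-u_g+O(\delta),
\]
and both summands are bounded. Hence
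\[
n_{N,\delta}(x,y,u)\ll\delta^{-1}\sum_g\int n_{M,C\delta}(x,\alpha_g,t)\,n_{M,C\delta}(\beta_g,y,u-u_g-t)\,dt .
\]
By Lemma~\ref{lem:factor}(3) and \eqref{eq:second},
\[
\sum_g\int n_{M,C\delta}(\beta_g,y,t)^2dt\ll\delta^{-1}\iint n_{M,C'\delta}(x',y,t)^2dx'dt\ll M^2\delta\log X .
\]
The other factor obeys the same bound. The Cauchy--Schwarz inequality now gives $n_{N,\delta}\ll M^2\log X$.
\end{proof}

\begin{prop}\label{prop:highlow}
For $\delta\le1$ we have $n_{N,\delta}\le CN\delta\log X+H$, where $\norm H_2^2\lesssim N\delta$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:sup} we may assume that $\delta<\Delta_0=N^{-1/3}$. Choose a Schwartz function $\Phi\ge1_{[-1,1]}$ with compactly supported Fourier transform, and a smooth cutoff $\chi\ge0$ such that
\[
n_{N,\delta}\le\sum_a\chi(\phi_a)\,\Phi\bigl((u-\phi_a)/\delta\bigr).
\]
A Littlewood--Paley decomposition gives
\[
\Phi(t/\delta)=\frac\delta{\Delta_0}\Phi_0(t/\Delta_0)+\sum_\Delta\frac\delta\Delta\psi_\Delta(t/\Delta).
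\]
Here $\Delta$ is dyadic with $\delta\ll\Delta\ll\Delta_0$, the $\psi_\Delta$ are wavelets, and $\Phi_0$ is bounded in the Schwartz class. By Lemma~\ref{lem:sup} the first term contributes $O(N\delta\log X)$. By Lemma~\ref{lem:var} the term indexed by $\Delta$ contributes a function of $L^2$-norm $\lesssim(\delta/\Delta)(N\Delta)^{1/2}\ll(N\delta)^{1/2}$.
\end{proof}

\section{The third moment of the incidence count}\label{sec:third}

\subsection{A Szemer\'edi--Trotter bound}

\begin{prop}\label{prop:ST}
Write $n=n_{N,\delta}$ and $\mu=N\delta$. Then
\[
\int_{\{n\ge X^\eps(1+\mu)\}}n^3\lesssim\mu^2,\qquad\text{and hence}\qquad\int n^3\lesssim\mu+\mu^3 .
\]
\end{prop}
\begin{proof}
It suffices to show that $|\{n\ge r\}|\lesssim\mu^2r^{-3}$ for $r\ge X^\eps(1+\mu)$.

Let $n(P)\ge r$. For a dyadic arc $I\in\mathcal I_L$ with $L\le N$, let $n^I$ be the number of incident $a$ with $\alpha_a\in I$. Choose $I$ to maximize $L^{\eps/2}n^I$. Then
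\[
N/L\gg n^I\ge r_L:=rL^{-\eps/2}\ge X^{\eps/2}(1+\mu).
\]
By maximality there is $c=c(\eps)>0$ such that each dyadic subarc of length $c|I|$ accounts for at most $n^I/6$ of these elements. So at least $r_L^2/2$ ordered pairs of them satisfy $|\alpha_a-\alpha_b|\gg1/L$.

Apply $\Theta_{I,J}$ with $L'=1$, and put $N'=N/L$. By \eqref{eq:slope} and the chain rule, these pairs become pairs in $\Ga_{N'}$ with $|\alpha_{a'}-\alpha_{b'}|\gg1$. Let $B_L$ be the set of points $\delta$-incident to at least $r_L^2/2$ such separated pairs in $\Ga_{N'}$. Lemma~\ref{lem:rescale} gives
\begin{equation}\label{eq:twoends}
|\{n\ge r\}|\ll\sum_LL\,|B_L| ,
\end{equation}
where $L$ is dyadic and $r_L\ll N'$.

Put $\Delta=X^{-\eps/4}r_L/N'$, so that $\delta\le\Delta\le1$, and tile $\Omega$ by cubes $Q$ of side $\asymp\Delta$. An element that is $\delta$-incident to one point of $Q$ is $C\Delta$-incident to all its points. Thus \eqref{eq:pair} gives
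\[
r_L^2\,|B_L\cap Q|\ll\delta^2\Delta\,\min_Qn_{N',C\Delta}^2 .
\]
If $Q$ meets $B_L$, then $n_{N',C\Delta}\ge r_L/2=X^{\eps/4}N'\Delta/2$ on $Q$. There $n_{N',C\Delta}\le2H$, with $H$ as in Proposition~\ref{prop:highlow}. Summing over $Q$, we find
\[
r_L^2\,|B_L|\lesssim(\delta/\Delta)^2N'\Delta\lesssim(N'\delta)^2/r_L .
\]
Insert this in \eqref{eq:twoends}.
\end{proof}

\subsection{Nearly tangent triples}

Proposition~\ref{prop:ST} uses the transversality of pairs of surfaces. To improve on it we use triples, and we first bound the number of nearly tangent ones. The \emph{width} of $(a,b,c)$ at $P=(p,u)$ is the least width of a strip in $\R^2$ containing $\nabla\phi_a(p)$, $\nabla\phi_b(p)$ and $\nabla\phi_c(p)$.

\begin{lem}\label{lem:collinear}
Let $\lambda$ be a finite positive measure on a fixed bounded subset of $\R^2$, and let $0<\sigma<1$. The triples of points lying in a strip of width $\sigma$ have $\lambda^{\otimes3}$-measure $O(\sigma^{-2}\sum_q\lambda(q)^3)$, where $q$ runs over a grid of squares of side $\sigma^{3/4}$.
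\end{lem}
\begin{proof}
Put $\tau=\sigma^{3/4}$ and $M_k=\sum_q\lambda(q)^k$. Fix $\Phi\in C_c^\infty(\R)$ with $\Phi\ge1_{[-C,C]}$, and set
\[
h_\sigma(\alpha,t)=\sigma^{-1}\int\Phi\bigl((t-v\cdot e_\alpha)/\sigma\bigr)\,d\lambda(v),\qquad 0\le\alpha<2\pi,\ t\in\R .
\]
The measure in question is $O(\sigma\int h_\sigma^3)$.

A strip of width $O(\tau)$ meets $O(1/\tau)$ squares, and each square meets such strips for a set of $(\alpha,t)$ of measure $O(\tau)$. H\"older's inequality gives
\[
\int h_\tau^3\ll\tau^{-4}M_3,\qquad\norm{h_\sigma-h_\tau}_\infty\ll\sigma^{-1}\tau^{-2/3}M_3^{1/3}.
\]
For $\rho\ge1/\tau$ we have $\int_{|\omega|\le\rho}|\hat\lambda(\omega)|^2d\omega\ll\rho^2M_2$. By Plancherel's theorem in $t$,
\[
\norm{h_\sigma-h_\tau}_2^2\ll\int_{\R^2}|\hat\lambda(\omega)|^2\,\frac{|\hat\Phi(\sigma|\omega|)-\hat\Phi(\tau|\omega|)|^2}{|\omega|}\,d\omega\ll\sigma^{-1}M_2\ll\sigma^{-1}\tau^{-2/3}M_3^{2/3}.
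\]
Hence $\sigma\int h_\sigma^3\ll(\sigma\tau^{-4}+\sigma^{-1}\tau^{-4/3})M_3=2\sigma^{-2}M_3$.
\end{proof}

\begin{lem}\label{lem:tangent}
Let $N^{-2/7}\le\sigma\le1$. There are $\lesssim N^3\sigma^2$ triples in $\Ga_N$ that are $\sigma^2$-incident to some point of $\Omega$ at which their width is at most $\sigma$.
\end{lem}
\begin{proof}
We may assume that $\sigma$ is small. Take such a triple and such a point. Move $p$ by at most $\sigma$ in the direction normal to the strip, and by at most $\sigma^2$ in the direction of the strip. The differences of $\phi_a,\phi_b,\phi_c$ remain $O(\sigma^2)$, and the width remains $O(\sigma)$. The triple is therefore $C\sigma^2$-incident, with width at most $C\sigma$, on a set of measure $\gg\sigma^5$.

At each point of $\Omega$, apply Lemma~\ref{lem:collinear} to the counting measure on the gradients of the $C\sigma^2$-incident elements. Put $L=\sigma^{-3/4}$. By \eqref{eq:phi}, each square $q$ corresponds to $O(1)$ pairs $I,J\in\mathcal I_L$, and conversely. Integrating, we see that the number $\mathcal T$ of our triples satisfies
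\[
\sigma^5\mathcal T\ll\sigma^{-2}\sum_{I,J}\int\bigl(n^{I,J}_{N,C\sigma^2}\bigr)^3\ll\sigma^{-2}L^2\int n_{N/L^2,C\sigma^2}^3\lesssim\sigma^{-7/2}(N\sigma^{7/2})^3 .
\]
We used \eqref{eq:dom}, Lemma~\ref{lem:rescale}, Proposition~\ref{prop:ST} and the inequality $N\sigma^{7/2}\ge1$.
\end{proof}

Call a triple \emph{$\kappa$-separated} if its three $\alpha$-coordinates are pairwise at least $\kappa$ apart, and so are its three $\beta$-coordinates. The second bound below says that three such surfaces have at most quadratic contact.

\begin{lem}\label{lem:volume}
Let $\kappa\ge N^{-1/4}$, and let $V$ be the set of points $\delta$-incident to all members of a $\kappa$-separated triple $(a,b,c)$. Then
\[
|V\cap\{\text{width}\ge\sigma\}|\ll\frac{\delta^3}{\kappa\sigma},\qquad|V|\ll\Bigl(\frac\delta\kappa\Bigr)^{5/2}.
\]
\end{lem}
\begin{proof}
The absolute Jacobian of $(p,u)\mapsto(u-\phi_a,u-\phi_b,u-\phi_c)$ is twice the area of the triangle formed by the gradients. It is $\gg\kappa\sigma$ where the width is at least $\sigma$. For each choice of signs, a fibre of this map is cut out by two equations that are bilinear in $(e_x,e_y)$. A fibre thus has $O(1)$ isolated points, and the area formula gives the first bound.

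For the second, divide the three matrices by $\sqrt N$. After splitting $V$ into boundedly many parts and choosing signs, both $e_x^\top(a-b)e_y$ and $e_x^\top(a-c)e_y$ are $O(\delta)$. Hence
\[
q(y):=\det\bigl((a-b)e_y,(a-c)e_y\bigr)=O(\delta).
\]
The function $q$ is a quadratic form in $e_y$. By \eqref{eq:cartan},
\[
|q(\beta_c+\pi/2)|\asymp|\sin(\alpha_a-\alpha_b)\sin(\beta_a-\beta_c)\sin(\beta_b-\beta_c)|\gg\kappa^3 ,
\]
the error $O(1/N)$ being of smaller order. So $y$ is confined to a set of measure $O((\delta/\kappa^3)^{1/2})$. For each $y$, the slice of $V$ has measure $O(\delta^2/\kappa)$ by \eqref{eq:pair}.
\end{proof}

\subsection{A gain over the Szemer\'edi--Trotter bound}

\begin{prop}\label{prop:gain}
Write $n=n_{N,1/N}$. If $X^{2\eps}\le r\le N^{1/14}$, then
\[
\int_{\{n\ge r\}}n^3\lesssim r^{-1/4}.
\]
\end{prop}
\begin{proof}
Put $\delta=1/N$ and $\kappa=r^{-1/4}$. Call $P$ \emph{narrow} if some arc of $\mathcal I_{1/\kappa}$ contains $\alpha_a$ for at least $n(P)/100$ incident elements $a$, or contains $\beta_a$ for that many. By \eqref{eq:dom}, Lemma~\ref{lem:rescale} and Proposition~\ref{prop:ST}, the narrow points contribute
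\[
\ll\kappa^{-1}\int_{\{n_{\kappa N,\delta}\ge r/100\}}n_{\kappa N,\delta}^3\lesssim\kappa .
\]

At every other point, at least half of the incident triples are $\kappa$-separated. It remains to sum $|V\cap\{n\ge r\}|$ over all $\kappa$-separated triples, with $V$ as in Lemma~\ref{lem:volume}. We split each $V$ according to the width.

\emph{Width at most $N^{-2/7}$.} Lemmas~\ref{lem:tangent} and~\ref{lem:volume} bound the contribution by
\[
\lesssim N^{3-4/7}(\delta/\kappa)^{5/2}=N^{-1/14}r^{5/8}\le r^{-3/8}.
\]

\emph{Width between $N^{-2/7}$ and $\kappa^2$.} By the same lemmas, the widths comparable to $\sigma$ contribute $\lesssim N^3\sigma^2\cdot\delta^3/(\kappa\sigma)=\sigma/\kappa$. The sum over dyadic $\sigma\le\kappa^2$ is $\lesssim\kappa$.

\emph{Width at least $\kappa^2$.} Each triple contributes $O(\delta^3/\kappa^3)$. Put $\Delta=X^{-2\eps}r/N\ge\delta$, and tile $\Omega$ by cubes $Q$ of side $\asymp\Delta$. At most $\min_Qn_{N,C\Delta}^3$ triples are $\delta$-incident to a point of $Q$. If $Q$ meets $\{n\ge r\}$, then $n_{N,C\Delta}\ge r$ on $Q$. By Proposition~\ref{prop:ST}, the contribution is
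\[
\ll\kappa^{-3}(\delta/\Delta)^3\int_{\{n_{N,C\Delta}\ge r\}}n_{N,C\Delta}^3\lesssim\kappa^{-3}(N\Delta)^{-1}\lesssim r^{-1/4}.\qedhere
\]
\end{proof}

\section{The lattice point counting problem}\label{sec:count}

Throughout this section $z,w\in\cK$ and $|R-\log X|\le2$. For $\gamma\in\Ga_X$ we write $u_\gamma=\log(\norm\gamma^2/X)$.

\subsection{Reduction to a single frequency}

For a wavelet $\psi$, put
\[
D_T(z)=\sup_{w,R}\Bigl|\sum_{\gamma\in\Ga_X}\psi\bigl(T(d_\Hyp(z,\gamma w)-R)\bigr)\Bigr|.
\]

\begin{lem}\label{lem:reduce}
Let $X^{1/4}\le T_0\le X^{1/3-\eps}$ and $X^{1/3+\eps}\le T_1\le X^{2/5}$. Then
\[
E^*(X,z)\lesssim X^{1/2}T_0^{1/2}+X/T_1+\sum_{T_0\le T\le T_1}D_T(z).
\]
Here $T$ is dyadic, and the wavelet defining $D_T$ does not depend on $z$.
\end{lem}
\begin{proof}
We use the smoothed form of Selberg's theorem: for fixed $\varphi\in C_c^\infty(-1,1)$,
\begin{equation}\label{eq:smooth}
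\int E(R+\delta t;z,w)\varphi(t)\,dt\ll X^{1/2}(\delta^{-1/2}+\log X).
\end{equation}
This is a standard consequence of the pre-trace formula; see \cite{PR} and \cite[Lem.~2.4]{Chamizo}. An eigenvalue $1/4+t_j^2$ with $t_j\ge1$ contributes $O(X^{1/2}t_j^{-3/2}(1+\delta t_j)^{-2}|f_j(z)f_j(w)|)$, and $\sum_{t_j\le T}f_j(z)^2\ll T^2$.

Let $\varphi_0,\varphi_1\in C_c^\infty(-1,1)$ be even functions of integral one. We require that $\varphi_1\ge0$, and that the moments of $\varphi_0$ of orders $1,\dots,\lceil20/\eps\rceil$ vanish. Put $\delta_0=X^{-\eps}/T_0$, $\delta_1=X^\eps/T_1$ and
\[
\cN_i(R)=\int\cN(R+\delta_it;z,w)\varphi_i(t)\,dt .
\]
By \eqref{eq:smooth}, $|\cN_0-\cM|\lesssim X^{1/2}T_0^{1/2}$. Moreover $\cN_1(R-\delta_1)\le\cN(R;z,w)\le\cN_1(R+\delta_1)$, and shifting $R$ by $\delta_1$ changes $\cM$ by $O(X\delta_1)$. It remains to estimate
\[
\cN_1(R)-\cN_0(R)=\sum_{\gamma\in\Ga_X}H(d_\Hyp(z,\gamma w)-R),\qquad
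\hat H(\tau)=\frac{\hat\varphi_0(\delta_0\tau)-\hat\varphi_1(\delta_1\tau)}{i\tau}.
\]

A dyadic partition of unity in $\tau$ gives $H(t)=\sum_T\psi_T(Tt)$ with wavelets $\psi_T$. The terms with $T>T_1$ are negligible. For $T<T_0$, the Schwartz seminorms of $\psi_T$ are $O((\delta_1T)^2+(\delta_0T)^{20/\eps})$. For $1\le T<T_0$, an annulus of width $1/T$ contains $O(X/T)$ of the points $\gamma w$ with $\gamma\in\Ga_X$, by \eqref{eq:selberg}. So the terms with $T<T_0$ contribute $O(XT_0\delta_1^2+1)\lesssim X/T_1$.
\end{proof}

\subsection{Fluctuations in Cartan boxes}

Let $X^{1/4}\le T\le X^{2/5}$, and put
\[
L=X^\eps T,\qquad N=X/L^2,\qquad\mu=X/T^3 .
\]
Let $\varphi=\varphi_0$ be as above. Let $\psi_1$ be an even wavelet with $\hat\psi_1=1$ on the support of $\hat\psi$. Define
\[
k(\alpha,\beta,u)=\sum_{\gamma\in\Ga_X}\varphi(L(\alpha-\alpha_\gamma))\,\varphi(L(\beta-\beta_\gamma))\,\psi_1(T(u-u_\gamma))
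\]
for $|u|\le C_1$, and set $k=0$ otherwise. Here $C_1$ is large in terms of $\cK$, and the constant defining $\Ga_X$ is large in terms of $C_1$.

\begin{lem}\label{lem:slice}
We have $D_T(z)\lesssim T^2\int_\T\cA_T[k(\cdot,\beta,\cdot)](z)\,d\beta+T$.
\end{lem}
\begin{proof}
Put $\Psi(\alpha,\beta,u)=\psi\bigl(T(u+b_z(\alpha)+b_w^*(\beta)+\log X-R)\bigr)$. By \eqref{eq:dist}, the sum defining $D_T$ equals $\sum_\gamma\Psi(\alpha_\gamma,\beta_\gamma,u_\gamma)+O(T)$.

Convolution with $T\psi_1(Tu)$ leaves $\Psi$ unchanged. Convolution with $L^2\varphi(L\alpha)\varphi(L\beta)$ changes it negligibly, by Taylor's formula and the vanishing moments of $\varphi$. The sum is therefore $L^2T\int k\Psi+O(T)$. For each $\beta$, use the definition of $\cA_T$ with $\rho=R-\log X-b_w^*(\beta)$.
\end{proof}

Let $m$ be the box count of Corollary~\ref{cor:box} for $\Ga_X$, with the present $L$ and with $\delta=X^\eps/T$. Then $|k|\ll m+X^{-10}$, and
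\begin{equation}\label{eq:mdom}
\int F(m)\ll\int F(n_{N,C\delta})
\end{equation}
for every nondecreasing $F$ with $F(0)=0$. Note that $N\delta\le\mu$.

\begin{lem}\label{lem:kvar}
We have $\norm k_2^2\lesssim\mu$.
\end{lem}
\begin{proof}
Let $(\alpha,\beta)\in I\times J$ with $I,J\in\mathcal I_L$. By Lemma~\ref{lem:factor}, $g_I=r_\alpha d_L\zeta_1$ and $h_J=\zeta_2d_Lr_\beta^{-1}$, where $\zeta=(\zeta_1,\zeta_2)$ lies in a fixed compact set. Write $\gamma=g_Iah_J$ and $\zeta_1a\zeta_2=(A_{ij})$. Then
\[
r_\alpha^{-1}\gamma r_\beta=\begin{pmatrix}LA_{11}&A_{12}\\A_{21}&A_{22}/L\end{pmatrix}.
\]
For $\gamma\in\Ga_X$ with $(\alpha_\gamma,\beta_\gamma)=(\alpha,\beta)+O(1/L)$, comparison with \eqref{eq:cartan} gives
\[
L(\alpha_\gamma-\alpha)=\frac{A_{21}}{A_{11}}+O(L^{-1}),\quad
L(\beta_\gamma-\beta)=\frac{A_{12}}{A_{11}}+O(L^{-1}),\quad
u_\gamma=\log\frac{A_{11}^2}N+O(L^{-2}).
\]
Conversely, $\gamma$ lies in this range whenever the three main terms are bounded.

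We have $\log(A_{11}^2/N)=\phi_a(p)+u_0$, where $p$ consists of the directions of the first row of $\zeta_1$ and the first column of $\zeta_2$, and $u_0$ is bounded and independent of $a$. These are the directions of $g_I^\top e_\alpha$ and $h_Je_\beta$. So $p$ lies in a square $B_{I,J}$ of side $O(1/L)$ centred at $(\beta_{g_I},\alpha_{h_J})$. These squares have bounded overlap, by Lemma~\ref{lem:factor}(3).

Let $\chi\in C_c^\infty(\R)$ equal $1$ on a sufficiently large interval. Regarding $\zeta$ and $p$ as independent variables, set
\[
K_\zeta(p,u)=\sum_{a\in\Ga_N}\varphi\Bigl(\frac{A_{21}}{A_{11}}\Bigr)\varphi\Bigl(\frac{A_{12}}{A_{11}}\Bigr)\chi\Bigl(\log\frac{A_{11}^2}N\Bigr)\chi(\phi_a(p))\,\psi_1\bigl(T(u-\phi_a(p))\bigr).
\]
For the values of $\zeta$, $p$ and $u_0$ attached to $(\alpha,\beta)$, and for $|u|\le C_1$, we have shown that
\[
k(\alpha,\beta,u)=K_\zeta(p,u-u_0)+O(m/L+X^{-10}).
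\]
By \eqref{eq:mdom} and \eqref{eq:second}, $\norm{m/L}_2^2\lesssim(\mu+\mu^2)/L^2\ll\mu$.

For the main term, apply Sobolev embedding in $\zeta$ at unit scale and in $p$ at scale $1/L$. This gives
\[
L^{-2}\sum_{I,J}\ \sup_{\zeta,\ p\in B_{I,J}}\int|K_\zeta(p,u)|^2du\ll\sum_{|i|+|j|\le5}\iiint\bigl|L^{-|j|}\partial_\zeta^i\partial_p^jK_\zeta(p,u)\bigr|^2dp\,du\,d\zeta ,
\]
where $\zeta$ ranges over a fixed compact set. Since $T\le L$, each derivative on the right is a bounded sum of functions covered by Lemma~\ref{lem:var} at scale $1/T$. Since $N\le T^2$, that lemma gives the bound $\lesssim N/T\le\mu$.
\end{proof}

\begin{prop}\label{prop:split}
\begin{enumerate}
\item We can write $k=k'+k''$ with $\norm{k'}_4^4\lesssim\mu+\mu^3$ and $\norm{k''}_3^3\lesssim\mu^2$.
\item For $X^{2\eps}\le r\le X^{1/100}$, we can write $k=k'+k''$ with $\norm{k'}_\infty\ll(1+\mu)r$ and $\norm{k''}_3^3\lesssim(1+\mu)^4r^{-1/4}$.
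\end{enumerate}
\end{prop}
\begin{proof}
For (1), let $k''$ be the restriction of $k$ to $\{m\ge X^\eps(1+C\mu)\}$. Its bound follows from \eqref{eq:mdom} and Proposition~\ref{prop:ST}. For the remainder, $\norm{k'}_4^4\lesssim(1+\mu)^2\norm k_2^2$, and Lemma~\ref{lem:kvar} applies.

For (2), note that $n_{N,C\delta}$ is at most a sum of $M\ll1+\mu$ translates of $n_{N,1/N}$ in the variable $u$. It is thus at most $M$ times the largest of them. Since $r\le N^{1/14}$, Proposition~\ref{prop:gain} gives
\[
\int_{\{n_{N,C\delta}\ge Mr\}}n_{N,C\delta}^3\le M^4\int_{\{n_{N,1/N}\ge r\}}n_{N,1/N}^3\lesssim M^4r^{-1/4}.
\]
Let $k''$ be the restriction of $k$ to $\{m\ge Mr\}$, and use \eqref{eq:mdom}.
\end{proof}

\subsection{Estimates for the maximal error}

In both proofs we apply Proposition~\ref{prop:max} to each slice in Lemma~\ref{lem:slice}, and then use Minkowski's and H\"older's inequalities in $\beta$.

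\begin{proof}[Proof of Theorem~\ref{thm:ae}]
Use Proposition~\ref{prop:split}(1). Apply \eqref{eq:max1} with $s=2$, taking $p=4$ for $k'$ and $p=3$ for $k''$. We get
\begin{align*}
\norm{D_T}_{L^3(\cK)}&\lesssim T^2\bigl(T^{-1/4}(\mu^{1/4}+\mu^{3/4})+T^{-1/6}\mu^{2/3}\bigr)\\
&=X^{1/4}T+X^{3/4}T^{-1/2}+X^{2/3}T^{-1/6}.
\end{align*}
Each term is at most $X^{5/8}$ when $X^{1/4}\le T\le X^{3/8}$. Lemma~\ref{lem:reduce} with $T_0=X^{1/4}$ and $T_1=X^{3/8}$ yields $\norm{E^*(X,\cdot)}_{L^3(\cK)}\lesssim X^{5/8}$. As $\eps$ is arbitrary, this proves the first assertion. The second follows from Markov's inequality and the Borel--Cantelli lemma along $X=e^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Put
\[
\eta_0=\frac{s-1}{8000},\qquad T_0=X^{1/3-\eta_0},\qquad T_1=X^{1/3+\eta_0},\qquad r=X^{(s-1)/100},
\]
and take $\eps$ small in terms of $s$. For $T_0\le T\le T_1$ we have $1+\mu\ll X^{3\eta_0}$. Use Proposition~\ref{prop:split}(2). Apply \eqref{eq:max1} with $p=4$ to $k'$, and \eqref{eq:max2} to $k''$. We get
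\[
\int D_T\,d\nu\lesssim T^2\bigl(T^{-(s-1)/4}X^{3\eta_0}r+X^{4\eta_0}r^{-1/12}\bigr)\ll X^{2/3+6\eta_0-(s-1)/1200}=X^{2/3-(s-1)/12000}.
\]
The other terms in Lemma~\ref{lem:reduce} are at most $X^{2/3-(s-1)/16000}$. This proves the estimate with $c=1/20000$.

By the Borel--Cantelli lemma, $\theta(z)\le2/3-c(s-1)$ for $\nu$-almost every $z$. Suppose that $\{\theta>2/3-\eta\}$ had dimension larger than $s=1+\eta/c$. By Frostman's lemma, its intersection with $\cK$ would carry a measure $\nu$ as in the statement, which is a contradiction. Letting $\eta\to0$ gives the bound for $\mathcal E$.
\end{proof}

\subsection{Equidistribution in small discs}

\begin{proof}[Proof of Corollary~\ref{cor:circles}]
Let $B$ have centre $w$ and radius $\varrho$. Consider a disc of radius $\varrho$ in $\Hyp$ whose centre is at distance $t$ from $z$, and let $\ell(t)$ be the length of its intersection with the circle of centre $z$ and radius $R$. The function $\ell$ is supported in $[R-\varrho,R+\varrho]$ and is $O(\varrho)$. By the hyperbolic law of cosines it first increases and then decreases, so its total variation is $O(\varrho)$.

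Choose $\vartheta'$ with $\theta(z)<\vartheta'<\vartheta$. Integration by parts gives
\[
2\pi\sinh R\cdot m_{z,R}(B)=\int\ell(t)\,d\cN(t;z,w)=\int\ell(t)\,d\cM(t;z,w)+O(\varrho\,e^{\vartheta'R}).
\]
The error is $o(\varrho^2e^R)$ in the stated range of $\varrho$. Uniformly in $w$, we have $\partial_t\cM=(1+o(1))\,2\pi\sinh t/\area(S)$. Finally, Fubini's theorem gives $\int\ell(t)\,2\pi\sinh t\,dt=2\pi\sinh R\cdot\area(B)$.
\end{proof}

\end{document}
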